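\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\les}{\lesssim}
\newcommand{\Loj}{{\L}ojasiewicz }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Infinite time blow-up for the Keller--Segel system]{{\L}ojasiewicz inequalities near collapsed states and infinite time blow-up for the Keller--Segel system}
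\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a \Loj inequality for the Keller--Segel free energy near sums of Dirac masses. We use it to describe the solutions of the parabolic-elliptic system on a bounded planar domain which blow up in infinite time, assuming no symmetry and no bound on the mass.

In every smooth domain such solutions have mass in $4\pi\mathbb N$ and must concentrate at a boundary point. In strictly convex domains they collapse completely, at one of only two rates, $e^{-ct}$ or $e^{-c\sqrt t}$. If the boundary is also analytic, the concentration points converge and we identify both constants.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\subset\R^2$ be a smooth bounded domain and let $\kappa$ be the curvature of $\partial\Om$, so that $\kappa=1$ for the unit disc. We consider the Keller--Segel system in the form of J\"ager and Luckhaus \cite{JL},
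\begin{equation}\label{eq:KS}
\partial_tu=\Delta u-\dv(u\na v),\quad -\Delta v=u-\si\ \text{ in }\Om,\qquad \partial_nu=\partial_nv=0\ \text{ on }\partial\Om.
\end{equation}
Here $M=\int u>0$ is the conserved mass, $\si=M/|\Om|$, and $v=Gu$ for the Neumann Green's function $G$ with mean zero. Every continuous $u_0\geq0$ has a maximal classical solution, which is positive for $t>0$. It satisfies $\frac d{dt}F(u)=-D(u)$, where
\[
F(u)=\int_\Om u\log u-\tfrac12uv,\qquad D(u)=\int_\Om u|\na(\log u-v)|^2 .
\]
If $\int u\log u$ stays bounded on a time interval, finite or not, then so does $\|u\|_{L^\infty}$, and the solution can be continued. See \cite{JL,S1} for these facts. Since $\partial_tu=\Delta u-\na u\cdot\na v+u(u-\si)$, the maximum principle also gives
\begin{equation}\label{eq:min}
\min u(t)\geq e^{-\si(t-t_0)}\min u(t_0)\quad\text{for }t\geq t_0.
\end{equation}

Solutions with $M<4\pi$ are bounded, while for $M>4\pi$ they can blow up in finite time \cite{Nagai,S1}. This paper concerns the third possibility, that a solution \emph{blows up in infinite time}, i.e.\ is global but unbounded. For this class of systems Senba and Suzuki \cite{SS2,S1} showed that along subsequences
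\begin{equation}\label{eq:SS}
u(t_n)\rightharpoonup\sum m_i\de_{a_i}+f,\qquad 0\leq f\in L^1(\Om),
\end{equation}
with $m_i=8\pi$ for $a_i\in\Om$ and $m_i=4\pi$ for $a_i\in\partial\Om$. This leaves open whether $f$ vanishes, which configurations of points occur, whether they depend on the sequence, and how fast the mass concentrates. The recent work of Choi and Seo \cite{CS} on generic singularities, which includes a result on grow-up at the critical mass, also describes such solutions through \eqref{eq:SS}.

More is known for related problems. On $\R^2$ infinite time blow-up occurs at mass $8\pi$ \cite{BCM,GM,DDDMW}, and Buseghin and Collot \cite{BC} have now determined its rate for all data with finite second moment. When $v$ satisfies a Dirichlet condition, Suzuki \cite{S2} obtained the quantisation of the total mass and related the concentration points to critical points of a Hamiltonian. For radial solutions of that problem Kavallaris and Souplet \cite{KS} found the rate $e^{2\sqrt{2t}}$. In contrast, radial solutions of \eqref{eq:KS} with mass $8\pi$ are bounded, by work of Mao and Li \cite{ML}. We know of no earlier result on the uniqueness of the limit or on the rate for \eqref{eq:KS}.

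To state our results, we call $a=(a_1,\dots,a_{k+l})$ a \emph{configuration of type $(k,l)$} if its points are distinct, the first $k$ lie in $\Om$ and the other $l$ lie on $\partial\Om$. With $m_i$ as above we set $\de_a=\sum m_i\de_{a_i}$, $\Phi_a=G\de_a$ and
\[
H(a)=\sum_{i<j}m_im_jG(a_i,a_j)+\frac12\sum_im_i^2\lim_{x\to a_i}\Big(G(x,a_i)+\frac4{m_i}\log|x-a_i|\Big).
\]
We view $H$ as a function on the manifold of configurations of a given type, with the metric $\sum m_i|da_i|^2$. By a \emph{limit} of a global solution we mean a weak limit of the measures $u(t_n)$ for some $t_n\to\infty$.

\begin{thm}\label{thm:general}
Let $\Om$ be any smooth bounded domain and suppose that $u$ blows up in infinite time. Then $M\in4\pi\mathbb N$. Every limit of $u$ is either a smooth steady state or of the form $\de_a$, where $a$ is a critical point of $H$ with at least one point on $\partial\Om$. At least one limit is of the second kind.
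\end{thm}

Thus blow-up in infinite time is never confined to the interior, whatever the mass. For strictly convex domains we can answer all of the above questions. If $k,l\geq1$ we set $\beta_i=\lim_{x\to a_i}|x-a_i|^4e^{\Phi_a(x)}$ and
\begin{equation}\label{eq:nu}
\nu(a)=\inf\Big\{\int_\Om e^{\Phi_a}|\na\psi|^2:\ 8\pi\sum_{i\leq k}\beta_i\psi(a_i)^2=1,\ \ \psi(a_j)=0\text{ for }j>k\Big\},
\end{equation}
where $\psi$ is smooth and constant near each point of $a$.

\begin{thm}\label{thm:convex}
Let $\kappa>0$ and suppose that $u$ blows up in infinite time. Then $M=4\pi(2k+l)$ for some $k\geq0$ and $l\geq1$, and the limits of $u$ are the measures $\de_a$, $a\in\cC$, for a compact connected set $\cC$ of critical points of $H$ of type $(k,l)$. Let
\[
\cQ(t)=\inf\Big\{\int_\Om\min_i|x-a_i|^2\,u(x,t)\,dx:\ a\text{ of type }(k,l)\Big\}.
\]
\begin{enumerate}
\item[(i)] If $k=0$ then $t^{-1}\log\cQ(t)\to-\si$.
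\item[(ii)] If $k\geq1$ then $e^{-C\sqrt t}\leq\cQ(t)\leq e^{-c\sqrt t}$ for large $t$. If moreover $\cC=\{a\}$ then
\[
t^{-1/2}\log\cQ(t)\to-8\sqrt{\nu(a)/\si}.
\]
\item[(iii)] If $\partial\Om$ is analytic, or if $M=4\pi$, then $\cC$ is a single point. Thus $u(t)\rightharpoonup\de_a$ as $t\to\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:critical}
Let $\kappa>0$ and $M=4\pi$. Then every solution is global. It is either bounded, or it converges to $4\pi\de_{a_1}$ for a single point $a_1\in\partial\Om$, with $\cQ(t)=e^{-(4\pi/|\Om|+o(1))t}$. The second case occurs for a non-empty open set of continuous initial data of this mass.
\end{cor}

\begin{rmk}
Our rates are for the second moment. They imply $\|u(t)\|_{L^\infty}\geq c/\cQ(t)$, but we prove no upper bound on this norm. We do not construct solutions as in (ii). For non-convex domains we claim only Theorem \ref{thm:general}.
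\end{rmk}

The proofs are based on an idea which Rupflin \cite{R}, building on \cite{MRS}, developed for almost harmonic maps near a simple bubble tree; see \cite{JXZ} for related inequalities for the Yamabe functional. One compares an almost critical point with a finite dimensional family of singular models, adapted to the domain through its Green's function. One then finds a variation of the bubble scale along which the derivative of the energy has a known sign. This bounds the scale by the gradient of the energy, and allows a classical \Loj inequality for the remaining parameters to be lifted to the singular setting.

Our models are the measures $\de_a$. As \eqref{eq:KS} is a gradient flow for a transport metric, what we adapt to the domain are the vector fields along which mass is moved. The signs come from $\kappa>0$ at boundary points and from $\si>0$ at interior points. For steady states on closed surfaces the latter sign goes back to Chen and Lin \cite{CL}. A new feature is that several bubbles are present and exchange mass. Heuristically, a boundary bubble acts as a pure sink, so without interior bubbles the remaining density drains at the rate in \eqref{eq:min}. An interior bubble of scale $\la$ stores an excess mass of order $\la^2|\log\la|$, which it loses to the boundary at a rate of order $\la^2$. This leads to (ii).

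We define the adapted test functions and state the \Loj inequality in Section \ref{sec:def}, and prove it in Sections \ref{sec:exp} and \ref{sec:loj}. Section \ref{sec:limits} identifies the limits of global solutions, and Section \ref{sec:flow} contains the proofs of the results above. Two technical lemmas are proved in the appendix.

\section{Definition of the adapted test functions}\label{sec:def}

Let $u\in C^1(\bar\Om)$ be positive with mass $M$. For a Lipschitz vector field $X$ tangent to $\partial\Om$, the first variation of $-F$ along $X$ is
\[
\cA[X]=\int_\Om u(\dv X+X\cdot\na v)=-\int_\Om uX\cdot\na(\log u-v).
\]
Hence
\begin{equation}\label{eq:CS}
|\cA[X]|^2\leq D\int u|X|^2 .
\end{equation}
If $\partial_n\varphi=0$ we write $\cA[\varphi]=\cA[\na\varphi]$. Along \eqref{eq:KS} this equals $\frac d{dt}\int\varphi u$.

At a point $x_0\in\Om$ we use the chart $z=x-x_0$ and set $\omega=0$, $\theta=1$. At $x_0\in\partial\Om$ we set $\theta=\frac12$ and use a conformal chart onto a half disc in $\{z_2\geq0\}$, depending smoothly on $x_0$, in which the metric is $e^{2\omega}|dz|^2$ with
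\[
\omega=-\kappa(x_0)z_2+O(|z|^2).
\]
Such a chart is obtained by composing a conformal collar with a real quadratic polynomial. Let $\mu$ be the measure $u\,dx$ on $\{|z|<2\de\}$, for a small $\de>0$. At boundary points we extend $\mu$, and all functions and vector fields, by reflection.

In either case $v=-\frac1{2\pi}\log|\cdot|*\mu+R_u$. On the (half) disc $\{|z|\leq\de\}$ the function $R_u$ is the integral of a smooth kernel against $u$, and at boundary points $\partial_2R_u=0$ on $\{z_2=0\}$. Symmetrising as in \cite{SS1}, we get for $X$ supported in $\{|z|\leq\de\}$
\begin{gather}
\theta^{-1}\cA[X]=\cA_0[X]+\int X\cdot\na(2\omega+R_u)\,d\mu,\label{eq:local}\\
\cA_0[X]=\int\dv X\,d\mu-\frac1{4\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,d\mu(x)d\mu(y).\notag
\end{gather}
The right hand sides are computed in the flat metric of the chart. For fields on the disc that are not reflection symmetric they only see the symmetric part, so we may use such fields too. A partition of unity shows that $|\int uX\cdot\na Gu|\leq C\|X\|_{W^{1,\infty}}\|u\|_{L^1}^2$ for every density $u$.

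If $X(0)=0$, and $|\mu|$ denotes the total mass, then
\begin{equation}\label{eq:split}
\cA_0[X]=\int\Big(\dv X-\frac{|\mu|}{2\pi}\frac{X\cdot z}{|z|^2}\Big)d\mu+B[X],\qquad B[X]=-\frac1{4\pi}\iint K_X\,d\mu d\mu,
\end{equation}
where
\[
K_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}-\frac{X(x)\cdot x}{|x|^2}-\frac{X(y)\cdot y}{|y|^2}.
\]
Suppose that $|\na X|\leq|z|g(|z|)$, where $g(s)\leq Cg(s')$ for $s\leq s'$. Treating the cases $|y|<\frac12|x|$ and $\frac12|x|\leq|y|\leq|x|$ separately gives $|K_X|\leq C|y|g(|x|)$ for $|y|\leq|x|$. Hence
\begin{equation}\label{eq:B}
|B[X]|\leq C\int|z|\,d\mu\int g(|z|)\,d\mu .
\end{equation}
For $X=z$ we have $K_X=-1$. For $X=|z|^2z$ we have $K_X=x\cdot y-2(x\wedge y)^2|x-y|^{-2}$, so
\begin{equation}\label{eq:quartic}
B[\na|z|^4]=\frac2\pi\iint\frac{(x\wedge y)^2}{|x-y|^2}\,d\mu d\mu-\frac1\pi\Big|\int z\,d\mu\Big|^2 .
\end{equation}

We now fix a compact set $\cC$ of critical points of $H$ of type $(k,l)$, with $M=4\pi(2k+l)$, and \emph{assume that $\kappa>0$ at all boundary points of these configurations}. We choose $\de$ so that the charts at the points $a_i$ are disjoint. Let $\chi_i=\chi(|z|)$ be a cut-off at $a_i$ which equals $1$ for $|z|\leq\frac\de2$ and is supported in $\{|z|<\de\}$.

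Let $u$ be close to $\{\de_a:a\in\cC\}$ in the Wasserstein distance $W_1$. By the implicit function theorem there is a unique nearby configuration $a=a(u)$ with
\begin{equation}\label{eq:centre}
\int_\Om\chi_iz_\alpha\,u=0\qquad(\alpha=1,2\text{ if }i\leq k,\quad\alpha=1\text{ if }i>k).
\end{equation}
Indeed the derivative of these integrals with respect to $a_i$ is $-m_i\mathrm{Id}+O(W_1(u,\de_a))$.

\begin{rmk}
Until the end of Section \ref{sec:loj} we assume that $u$ lies in a sufficiently small neighbourhood of this kind and that $a=a(u)$. The constants in $\les$, $\approx$ and $O(\cdot)$ may depend on $\Om$, on $\cC$ and on the vector $p$ below.
\end{rmk}

Let $d^2=\sum\chi_i|z|^2+1-\sum\chi_i$, so that $d$ is comparable to the distance to $\{a_i\}$. With $\mu_i$ the measure $\mu$ at $a_i$, we set
\begin{gather*}
Q=\int d^2u,\quad q=\int d^{5/2}u,\quad V_i=\int\chi_i|z|^2u,\quad L=\log\frac1Q,\quad\eta=\sqrt{Q(1+D)},\\
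e_i=|\mu_i|-8\pi,\qquad\la_i=\int|z|\,d\mu_i,\qquad\La=\sum_{j>k}\int|z_2|\,d\mu_j .
\end{gather*}
For $i\leq k$ let $E_i\geq0$ be the first term on the right of \eqref{eq:quartic} for $\mu=\mu_i$. We set $E_j=0$ for $j>k$ and $E=\sum E_i$. Note that $\la_i+\La\les\sqrt Q$ and $Q=\sum V_i+O(q)$. Negligible errors will be bounded by
\[
\cN=Q^{1/10}\big(\La+Q(1+D)\big).
\]

Our test functions are adapted to the operator $\cL_a=\Delta+\na\Phi_a\cdot\na$. In the chart at $a_i$ we have $\Phi_a=-4\log|z|+R_a$, and the definition of $H$ gives
\begin{equation}\label{eq:b}
b_i:=\na R_a(0)=m_i^{-1}\partial_{a_i}H(a).
\end{equation}
Thus $\cL_a=e^{-2\omega}(\cL^0+\na R_a\cdot\na)$, where $\cL^0=\Delta-4|z|^{-2}z\cdot\na$. Since $\Delta\Phi_a=\si$ away from the points $a_i$, we have
\begin{equation}\label{eq:barrier}
\cL_ae^{-s\Phi_a}=-se^{-s\Phi_a}\big(\si+(1-s)|\na\Phi_a|^2\big),\qquad e^{-\Phi_a}\approx d^4.
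\end{equation}
We write $f\in C^j_\beta$ if the restriction of $f$ to $\{r<d<2r\}$, rescaled to unit size, has $C^{j,1/2}$ norm $O(r^\beta)$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:linear}
Let $\tau\in\{0,\si\}$ and $f\in C^0_{5/2}$. There is a unique solution of $(\cL_a-\tau)\zeta=f$, $\partial_n\zeta=0$, which tends to zero at the points $a_i$. Near $a_i$ it satisfies $\zeta-c_i|z|^4\in C^2_{21/5}$ for a constant $c_i$, with uniform bounds. If $f$, expressed in the charts near the points $a_i$, depends smoothly on $a$, then $c_i$ is continuous in $a$ and $|\partial_a\zeta|\les d^3$.
\end{lemma}

We set $\varphi_i=\chi_i|z|^4\log\frac1{|z|}$, and let $\Theta$ be the solution of $\cL_a\Theta=-d^{5/2}$. It is positive away from the points $a_i$.

If $k\geq1$ we also fix $p\in(0,\infty)^k$ and define two functions with value $p_i$ at the interior points and $0$ at the boundary points of $a$. The first is $\psi=\sum_{i\leq k}p_i\chi_i+\zeta$, with $\zeta$ chosen so that
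\begin{equation}\label{eq:psi}
\cL_a\psi=0.\qquad\text{Then }\psi=p_i-\gamma_i|z|^4+O(|z|^{21/5})\text{ near }a_i,\ i\leq k.
\end{equation}
Near an interior point $\cL_a(|z|^4+|z|^{9/2})=\frac94|z|^{5/2}+O(|z|^3)\geq0$. So a positive solution of $\cL_aw=0$ which tends to zero at $a_i$ is at least $c|z|^4$. Applied to $1-\psi$, this gives
\begin{equation}\label{eq:gamma}
\gamma_i\approx1\quad\text{if }p=(1,\dots,1)\text{ and }l\geq1.
\end{equation}
If $p=(1,\dots,1)$ and $l=0$ then $\psi\equiv1$.

For the second function, note that $h_i(z)=2\na^2R_a(0)(z,z)-\si|z|^2$ is harmonic, so that $\cL^0(|z|^2h_i)=-4h_i$. Also $\cL_a|z|^2=-4+2b_i\cdot z+\si|z|^2+h_i+O(|z|^3)$. Therefore
\[
(\cL_a-\si)\big(1-\tfrac\si4|z|^2-\tfrac\si{16}|z|^2h_i\big)=-\tfrac\si2b_i\cdot z+O(|z|^3).
\]
By Lemma \ref{lem:linear} we can thus choose $\psi^*=\sum_{i\leq k}p_i\chi_i(1-\frac\si4|z|^2-\frac\si{16}|z|^2h_i)+\zeta^*$ with
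\begin{equation}\label{eq:psistar}
(\cL_a-\si)\psi^*=-\frac\si2\sum_{i\leq k}p_i\chi_i\,b_i\cdot z .
\end{equation}
The $b_i$ are small near $\cC$, so $(\cL_a-\si)(\psi-\psi^*)\leq-\frac\si2\psi$. By the maximum principle $\psi>\psi^*$ away from the points $a_i$. Hence the quantities
\[
Z=\int\psi u-8\pi\sum p_i,\qquad U=\int\psi^*u-8\pi\sum p_i
\]
satisfy, for every $\eps>0$,
\begin{equation}\label{eq:ZU}
0<Z-U=\frac\si4\sum_{i\leq k}p_iV_i+O(q),\qquad\sum_{i\leq k}V_i+q\leq\eps Q+C_\eps(Z-U).
\end{equation}

We can now state our \Loj inequality.

\begin{thm}\label{thm:loj}
Let $\cC$ be as above. For every positive $u\in C^1(\bar\Om)$ of mass $M$ in a $W_1$-neighbourhood of $\{\de_a:a\in\cC\}$ we have $D=D(u)>0$ and
\[
Q+W_1(u,\de_a)^2+|\na H(a)|^2\leq CD(1+|\log D|),\qquad a=a(u).
\]
If $\partial\Om$ is analytic, there is $\gamma>0$ so that $u$ has distance at most $C(D(1+|\log D|))^\gamma$ from the set $\{\de_b:\na H(b)=0\}$.
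\end{thm}

\section{Properties of the free energy near collapsed states}\label{sec:exp}

\subsection{Basic properties of the first variation}

\begin{lemma}\label{lem:basic}
We have $|e_i|+W_1(u,\de_a)+\|R_u-R_a\|_{C^2}\les\eta$, and $|e_i|\les\sqrt{QD}+Q$ for $i\leq k$. For the indices in \eqref{eq:centre},
\begin{equation}\label{eq:force}
\cA[\chi_iz_\alpha]=\partial_{a_{i,\alpha}}H(a)+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{eq:local} to $X=\chi_iz$. The left hand side is $O(\sqrt{QD})$ by \eqref{eq:CS}, and $\cA_0[X]=\cA_0[z]+O(Q)=-\frac1{4\pi}|\mu_i|e_i+O(Q)$. The last term of \eqref{eq:local} is $O(\sqrt Q)$, and for $i\leq k$ it is $O(Q)$ by \eqref{eq:centre}. This bounds $e_i$. The other two quantities are $O(\sqrt Q+\sum|e_i|)$.

The gradient of $\chi_iz_\alpha$ is $\chi_i\partial_\alpha+O(d)$, and by \eqref{eq:CS} the error contributes $O(\sqrt{QD})$. As $\cA_0$ vanishes on constant fields, $\cA_0[\chi_i\partial_\alpha]=O(Q)$. So \eqref{eq:force} follows from \eqref{eq:local} and \eqref{eq:b}.
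\end{proof}

\begin{lemma}\label{lem:expand}
Let $X=\sum c_i\chi_iz+X^0$ be tangent to $\partial\Om$, with $X^0(a_i)=0$ and $|c_i|+\|X^0\|_{W^{1,\infty}}\les1$. Then
\begin{align*}
\cA[X]={}&\int_\Om(\dv X+X\cdot\na\Phi_a)u+\sum c_i\Big(2m_i-\frac{\theta_ie_i^2}{4\pi}\Big)+\sum\theta_iB_i[\chi_iX^0]\\
&+O\Big(\eta Q+\eta\int|X^0|d^{-1}u\Big).
\end{align*}
\end{lemma}

\begin{proof}
For $\chi_iX^0$ we use \eqref{eq:local} and \eqref{eq:split}, and replace $|\mu_i|$ by $8\pi$ and $R_u$ by $R_a$ using Lemma \ref{lem:basic}.

For $(1-\sum\chi_i)X^0$ we split $u=u'+u''$, where $u'$ is the restriction to the sets $\{|z|<\frac\de4\}$. On the support of this field $\na(Gu'-\Phi_a)=O(\eta)$. The interaction of $u''$ with itself is $O(\|u''\|_{L^1}^2)=O(Q^2)$.

For $\chi_iz$, replacing $R_u$ by $R_a$ costs $O(\eta Q)$, by \eqref{eq:centre} and because $\partial_2(R_u-R_a)(0)=0$ at boundary points. By \eqref{eq:B} we have $B_i[\chi_iz]=\frac1{4\pi}|\mu_i|^2+O(Q^{3/2})$. Replacing $|\mu_i|$ by $8\pi$ in \eqref{eq:split} produces the term $-\frac1{2\pi}e_i|\mu_i|+O(\eta Q)$. These two terms add up to $16\pi-\frac1{4\pi}e_i^2+O(\eta Q)$, and $16\pi\theta_i=2m_i$.
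\end{proof}

\subsection{Control of the bubble scales}

The first moment $\la_i$ plays the role of the scale of the $i$th bubble. The terms with a sign will be $E_i$ and $\La$, and these can vanish for measures supported on a line. We now show that they still control the scales.

\begin{lemma}\label{lem:core}
We have $\la_i^2\les E_i+Q^{3/2}(1+D)$ for $i\leq k$ and $\la_j^2\les\La^2+Q^{3/2}(1+D)$ for $j>k$. In particular $L\la_j^2\les\cN$ for $j>k$.
\end{lemma}

\begin{proof}
We drop the index, and first prove that for all $r>0$
\begin{equation}\label{eq:tail}
\int_{|z|>r}|z|\,d\mu\les\frac{\la^2}r+Q^{3/4}(1+D)^{1/2}.
\end{equation}
Let $\rho=Q^{1/4}$. Set $g(s)=\frac{s^2}{s+r}$ for $s\leq\rho$ and $g(s)=g(\rho)$ for $s>\rho$, and let $X=\chi g(|z|)z$. By \eqref{eq:CS} and \eqref{eq:local} we have $|\cA_0[X]|\les\rho\sqrt{QD}+Q$. As $|\na X|\les|z|^2/r$, we get from \eqref{eq:split} and \eqref{eq:B} that
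\[
\cA_0[X]=\int\chi\,(sg'-2g)\big|_{s=|z|}\,d\mu+O\Big(\frac{\la^2}r+\eta\la+Q\Big).
\]
Now $sg'-2g\leq0$ everywhere, and $sg'-2g=-s^3(s+r)^{-2}\leq-\frac s4$ for $r<s<\rho$. Since $\int_{|z|\geq\rho}|z|\,d\mu\les Q/\rho$, this gives \eqref{eq:tail}.

If the lemma fails, there is a sequence along which $Q^{3/2}(1+D)=o(\la^2)$, and either $E_i=o(\la^2)$ or $\int|z_2|\,d\mu=o(\la)$. As $\la^2\les Q$, we have $\eta\to0$. Let $\mu^n$ be the image of $\mu$ under $z\mapsto z/\la$. By \eqref{eq:tail} and \eqref{eq:centre} a subsequence converges to a measure $\mu^\infty$ on $\R^2$ with mass $8\pi$, barycentre $0$ and first moment $1$. In particular $\mu^\infty$ is not a Dirac mass.

For $X\in C_c^\infty(\R^2,\R^2)$ we apply \eqref{eq:CS} and \eqref{eq:local} to $\la X(\cdot/\la)$. This shows that $\cA_0[X]$, computed for $\mu^n$, is $O(\eta)$ and so tends to zero. Take $X=(z-z_0)\chi(|z-z_0|/\eps)$, and let $n\to\infty$ and then $\eps\to0$. We find that $m=\mu^\infty(\{z_0\})$ satisfies $2m=\frac1{4\pi}m^2$. As $m<8\pi$, the measure $\mu^\infty$ has no atoms.

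The diagonal is thus a null set for $\mu^\infty\otimes\mu^\infty$. We can therefore pass to the limit and obtain $\cA_0[X]=0$ for $\mu^\infty$. Our assumption on $E_i$, or on $\int|z_2|\,d\mu$, forces $\mu^\infty$ to be supported on a line $\{n_0\cdot z=0\}$ with $|n_0|=1$. But for $X=f(z)(n_0\cdot z)n_0$ we then get $0=\cA_0[X]=\int f\,d\mu^\infty$ for every $f\in C_c^\infty$. This is a contradiction.
\end{proof}

\subsection{Expansion of the free energy in the adapted directions}

We first consider the variation which dilates all bubbles. Here we use that $\kappa>0$.

\begin{lemma}\label{lem:virial}
There is $c>0$ so that $\cA[d^2]\leq-c\La+CQ(1+D)$.
\end{lemma}

\begin{proof}
Near a boundary point $a_j$ we have $\na d^2=2e^{-2\omega}z=2z+4\kappa_jz_2z+O(|z|^3)$, where $\kappa_j=\kappa(a_j)$. Let $\rho=K\sqrt Q$ for a large constant $K$, let $h=\frac{|z|}{|z|+\rho}$, and split
\[
\na d^2=X+X',\qquad X'=\sum_{j>k}4\kappa_j\chi_j(1-h)z_2z .
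\]
As $|X'|\les\rho d$, we get $|\cA[X']|\les KQ\sqrt D$ from \eqref{eq:CS}.

We apply Lemma \ref{lem:expand} to $X$, with all $c_i=2$. Using $z\cdot\na h=h(1-h)$ we compute
\[
\dv X+X\cdot\na\Phi_a=-4+2\sum_i\chi_ib_i\cdot z-4\sum_{j>k}\kappa_j\chi_jz_2(1+h^2)+O(d^2).
\]
The constant contributes $-4M$, which cancels $\sum2c_im_i$. The second term has integral zero by \eqref{eq:centre}. By \eqref{eq:B} the terms $B_i$ are $O(Q+\sum_{j>k}\la_j^2/\rho)$, and all other errors are $O(\eta^2)$. Finally, Lemma \ref{lem:core} and $\La\les\sqrt Q$ give $\la_j^2/\rho\les K^{-1}\La+Q(1+D)$. The claim follows for $K$ large.
\end{proof}

\begin{lemma}\label{lem:main}
With $P=\int e^{-\Phi_a}u$ we have
\begin{align}
\cA[\varphi_i]&=-4V_i+\big(\tfrac12L+O(\log L)\big)E_i+O(L^{-1}Q+q+\cN),\label{eq:Alog}\\
\cA[\Theta]&=-q+O(E+\cN),\label{eq:ATheta}\\
\cA[e^{-\Phi_a}]&=-\si P+O(E+\cN),\label{eq:AP}\\
\cA[\psi]&=-\textstyle\sum_{i\leq k}\gamma_iE_i+O(\cN),\label{eq:Apsi}\\
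\cA[\psi^*]&=\si U+O(E+QD+\cN).\label{eq:Astar}
\end{align}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:expand}. In each case its error term is $O(\eta QL)=O(\cN)$. If $|\na X^0|\les d^2$, then $|B_i|\les\la_i^2\les E_i+\cN$ by \eqref{eq:B} and Lemma \ref{lem:core}. Together with \eqref{eq:barrier} for $s=1$, this gives \eqref{eq:ATheta} and \eqref{eq:AP}.

For $i\leq k$, \eqref{eq:quartic} and \eqref{eq:centre} give $B_i[\na|z|^4]=E_i+O(Q^2)$. By \eqref{eq:B} with $g(s)=s^{6/5}$, the remainder in \eqref{eq:psi} and the cut-off contribute $O(Q^{11/10})$. This proves \eqref{eq:Apsi}.

For $\psi^*$ we have $c_i=-\frac\si2p_i$ for $i\leq k$ and $c_j=0$ for $j>k$. The right hand side of \eqref{eq:psistar} has integral zero against $u$. So the main terms add up to $\si U$, and \eqref{eq:Astar} follows because $e_i^2\les QD+Q^2$ for $i\leq k$.

Finally, $\cL^0(|z|^4\log\frac1{|z|})=-4|z|^2$, so $\int u\,\cL_a\varphi_i=-4V_i+O(q)$. To compute $B_i$ we write $\log\frac1{|z|}=\frac12L+\log\frac{\sqrt Q}{|z|}$. The first summand contributes $\frac12LE_i+O(\cN)$; at boundary points this follows from $L\la_j^2\les\cN$. For the second we use \eqref{eq:B} with $g(s)=s(1+|\log(s/\sqrt Q)|)$. The integral of $g(|z|)$ over $\{L^{-2}\leq|z|/\sqrt Q\leq L^2\}$ is $O(\la_i\log L)$, and over the complement it is $O(L^{-1}\sqrt Q)$. So this summand contributes $O(\la_i^2\log L+L^{-1}Q)$, and Lemma \ref{lem:core} gives \eqref{eq:Alog}.
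\end{proof}

\section{Proof of Theorem \ref{thm:loj}}\label{sec:loj}

We may assume that $D\leq1$. By \eqref{eq:CS}, the quantities $\cA[d^2]$ and $\cA[\psi^*]$ are $O(\sqrt{QD})$, while $\cA[\varphi_i]$, $\cA[\Theta]$ and $\cA[\psi]$ are $O(\sqrt{qD})$. Lemma \ref{lem:virial} thus gives $\La\les\sqrt{QD}+Q$, and hence $\cN\les Q^{1/10}(Q+D)$. From \eqref{eq:ATheta} we get $q\les D+E+\cN$. We choose $p=(1,\dots,1)$.

Suppose first that $l\geq1$. Then \eqref{eq:Apsi} and \eqref{eq:gamma} give $E\les\sqrt{qD}+\cN$, which holds trivially if $k=0$. So $E+q\les D+\cN$. Summing \eqref{eq:Alog} over $i$ yields
\[
Q\les L(D+\cN)+L^{-1}Q .
\]
As $Q$ is small, this implies $Q\les LD$.

If $l=0$ then $Z=0$, and \eqref{eq:ZU} gives $Q\les-U$. Hence $Q\les\sqrt{QD}+E+\cN$ by \eqref{eq:Astar}, while $LE\les Q+D$ by \eqref{eq:Alog}. So in this case $Q\les D$.

In both cases $D>0$ and $Q\les D(1+|\log D|)$. The bounds on $W_1(u,\de_a)$ and $\na H(a)$ follow from Lemma \ref{lem:basic} and \eqref{eq:CS}. If $\partial\Om$ is analytic, then so are the charts and the regular part of $G$ in these charts, and hence so is $H$. The last claim then follows from the classical inequality $\dist(a,\{\na H=0\})\les|\na H(a)|^{2\gamma}$ of \cite{Loj}. \qed

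\section{Limits of global solutions}\label{sec:limits}

To apply these estimates we need to know that a global solution dissipates only a finite amount of energy. Let $\Sigma$ be the double of $\bar\Om$, to which we extend $u$ evenly. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:entropy}
Let $u$ be a bounded density of mass $M$.
\begin{enumerate}
\item[(a)] If $\int_{B_\rho}u\leq8\pi+K\rho^{2/3}$ for all balls $B_\rho\subset\Sigma$, then $F(u)\geq-C(K,M,\Om)$.
\item[(b)] If $\int_{B_{\rho_0}}u\leq m<8\pi$ for all balls of some radius $\rho_0$, then $\int u\log u\leq C(1+|F(u)|)$, where $C=C(m,\rho_0,M,\Om)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:finite}
Every global solution satisfies $\int_0^\infty D\,dt<\infty$.
\end{lemma}

\begin{proof}
Choose $t_n\to\infty$ so that $u(t_n)$ converges weakly. As $F$ is decreasing, it suffices to verify the hypothesis of Lemma \ref{lem:entropy}(a) for $u(t_n)$, uniformly in $n$. We use the bump function of \cite{BCKZ}, with a shrinking radius.

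We work in the chart at a point $x_0\in\bar\Om$. Let $m_0$ be the mass that the limit of $\mu(t_n)$ gives to $0$, and let $\eps>0$ be small. Since $|\frac d{dt}\int\varphi u|\leq C\|\varphi\|_{C^2}$, there are a small $r>0$ and $s_0\in(0,\eps r)$ so that for large $n$ and $t\in[t_n,t_n+s_0^2]$
\[
\mu(B_r)\leq m_0+2\eps,\qquad\mu(B_r\setminus B_{r/4})\leq2\eps .
\]
Set $\varphi=(1-s^{-2}|z-y|^2)_+^2$ and $Y(s,t)=\max_{|y|\leq r/2}\int\varphi\,d\mu(t)$. We claim that for a large constant $K$
\begin{equation}\label{eq:Y}
Y(s,t_n)\leq\max(m_0-\eps,\,8\pi+Ks)\quad\text{for all }s\leq s_0.
\end{equation}

Suppose that this fails for some $s_1$. Let $s(t)^2=s_1^2-(t-t_n)$ and $Y=Y(s(t),t)$. Consider a time at which $Y>\max(m_0-\eps,8\pi+Ks)$, and a maximiser $y$. Then $|y|<r/2$, so $\int\na\varphi\,d\mu=0$. Let $m=\mu(B_s(y))$ and $w=m-Y$. We have $w+\mu(B_r\setminus B_s(y))\leq3\eps$.

Rescale $B_s(y)$ to the unit disc $B_1$. Then $\int_{B_1}|z|^2d\mu\leq w$, and $\int\na\varphi\,d\mu=0$ gives $|\int_{B_1}z\,d\mu|\leq w$. By \eqref{eq:split} and \eqref{eq:quartic}, the restriction of $\mu$ to $B_1$ contributes at least
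\[
\frac1\pi(m-8\pi)\Big(m-2\int_{B_1}|z|^2d\mu\Big)-\frac{w^2}\pi\geq7(m-8\pi)-\eps w
\]
to $\cA_0[\na\varphi]$. The rest of $\cA_0[\na\varphi]$ is $\int\na\varphi\cdot(J-J(0))\,d\mu$, where $J$ is the gradient of the logarithmic potential of the mass outside $B_1$. We have $\int_{|z|>1}|z|^{-1}d\mu\les\eps$ and $|\na\varphi|\les|z|(1-|z|)$. So the integrand is $O(\eps|z|^2)$ and the integral is $O(\eps w)$.

We now undo the rescaling. The shrinking of $s$ contributes at least $-s^{-2}w$ to $Y'$. The last term of \eqref{eq:local} is $O(s^{-1})$, and so is the error from freezing $e^{-2\omega}\geq\frac12$ at $y$. Since $m-8\pi=Y-8\pi+w$, we obtain at almost every such time
\[
s^2Y'\geq3(Y-8\pi)-Cs\geq2(Y-8\pi).
\]
So the assumed lower bound on $Y$ persists, and $Y\to\infty$ as $s\to0$. This is impossible, which proves \eqref{eq:Y}.

Letting $n\to\infty$ and $s\to0$ in \eqref{eq:Y} gives $m_0\leq8\pi$. Hence $Y(s,t_n)\leq8\pi+Ks$. Choosing $s=\rho^{2/3}$ yields $\mu(B_\rho(y))\leq8\pi+C\rho^{2/3}$ for $|y|\leq r/2$ and small $\rho$. Finitely many such neighbourhoods cover $\Sigma$.
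\end{proof}

\begin{lemma}\label{lem:limits}
Every limit of a global solution is a smooth steady state or of the form $\de_a$ with $\na H(a)=0$. If all limits are steady states then the solution is bounded.
\end{lemma}

\begin{proof}
We have $W_1(u(t),u(t'))\les\int_t^{t'}\sqrt D$. So by Lemma \ref{lem:finite} each limit $u_\infty$ is the limit of a sequence $u_n=u(t_n)$ with $D(u_n)\to0$.

We argue as in \cite{BM}. The functions $f_n=(u_ne^{-v_n})^{1/2}$ satisfy $4\int e^{v_n}|\na f_n|^2=D(u_n)$, and $v_n\geq-C$. Hence a subsequence converges to a constant $c$ in $H^1$, and so in every $L^p$, $p<\infty$. Let $S\subset\Sigma$ be the finite set of atoms of the extension of $u_\infty$ with mass at least $4\pi$. Near any other point Jensen's inequality bounds $e^{v_n}$ in $L^p$ for some $p>1$. Thus $u_\infty=c^2e^{Gu_\infty}$ away from $S$.

If $S$ is empty, then $u_\infty$ is a smooth steady state by elliptic regularity. Otherwise $e^{Gu_\infty}$ is not integrable, so $c=0$ and $u_\infty$ is supported on $S$. Passing to the limit in \eqref{eq:local} for $X=\chi z$ shows that each atom has mass $8\pi$ in $\Sigma$. So $u_\infty=\de_a$, and the fields $X=\chi\partial_\alpha$ give $\na H(a)=0$.

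If no limit has atoms, then by compactness the hypothesis of Lemma \ref{lem:entropy}(b) holds uniformly in $t$. So $\int u\log u$ is bounded, and hence so is $u$.
\end{proof}

\section{Convergence of the Keller--Segel flow}\label{sec:flow}

Let $u$ blow up in infinite time, and let $\cO$ be the compact connected set of its limits. By Lemma \ref{lem:limits} it contains a measure $\de_a$, of type $(k,l)$ say. In this section we assume that \emph{either $\kappa>0$ or $l=0$}.

The elements $\de_a\in\cO$ of type $(k,l)$ form a closed subset of $\cO$. Indeed, if points collided or reached the boundary, the limit would have an atom too large for Lemma \ref{lem:limits}. They also form an open subset, because Theorem \ref{thm:loj} excludes nearby steady states. So every limit has this form.

Hence $a(t)=a(u(t))$ is defined for large $t$ and approaches a compact connected set $\cC$ of critical points, and $Q,Z,U\to0$. Moreover $Q\approx\cQ$. To see this, let $b$ be a configuration which almost realises $\cQ$. The integrals \eqref{eq:centre} at $b$ are $O(\sqrt{\cQ})$, and so after relabelling $|a-b|\les\sqrt{\cQ}$.

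Differentiating \eqref{eq:centre} and using \eqref{eq:force} gives
\begin{equation}\label{eq:a}
|a'|\les1,\qquad a'=\na H(a)+O(\eta).
\end{equation}
For each of our test functions $\frac d{dt}\int\varphi u=\cA[\varphi]+a'\cdot\int\partial_a\varphi\,u$. For $\varphi_i$, $\Theta$, $e^{-\Phi_a}$ and $\psi$ the last term is $O(|a'|q)=o(q)+O(\cN)$. For $d^2$ and $\psi^*$ it is $O(|a'|Q)$, by \eqref{eq:centre}.

We write $[f]=\int_t^{t+1}f$, and evaluate all other quantities at time $t$ unless indicated. By Lemma \ref{lem:virial} we have $Q'\leq-c\La+CQ(1+D)$. Since $D$ is integrable, this implies
\begin{equation}\label{eq:window}
\sup_{[t,t+1]}Q+[\La]\les Q,\qquad Q(t+1)\les[Q],\qquad[\cN]\les Q^{11/10},\qquad[QD]=o(Q).
\end{equation}
We integrate \eqref{eq:Alog} and use $|\int\varphi_iu|\les q$. For interior points this gives $[LE]\les Q$. For boundary points it gives $[V_j]\les\sup_{[t,t+1]}q+o(Q)$. Therefore
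\begin{equation}\label{eq:EQ}
[E]\les L^{-1}Q,\qquad Q(t+1)\les\sup_{[t,t+1]}\Big(\sum_{i\leq k}V_i+q\Big)+o(Q).
\end{equation}

\begin{lemma}\label{lem:k0}
If $k=0$ then $t^{-1}\log Q\to-\si$.
\end{lemma}

\begin{proof}
By \eqref{eq:AP} we have $[|P'+\si P|]=o(Q)$. Also $q\leq\eps Q+C_\eps P$ for every $\eps>0$. So \eqref{eq:EQ} gives
\[
P(t+1)=e^{-\si}P+o(Q),\qquad Q(t+1)\leq\tfrac12e^{-\si}Q+CP .
\]
For every $\tau>0$ and all large $t$ we conclude that
\begin{equation}\label{eq:contract}
(P+\tau Q)(t+1)\leq(e^{-\si}+C\tau)(P+\tau Q)(t).
\end{equation}
This is the upper bound on $Q$. The lower bound $Q\geq ce^{-\si t}$ follows from \eqref{eq:min}.
\end{proof}

If $k\geq1$, then $Z$ is a neutral and $U$ an unstable mode. The next lemma, proved in the manner of \cite{MZ}, says that the neutral mode dominates.

\begin{lemma}\label{lem:neutral}
Let $k\geq1$ and $p\in(0,\infty)^k$. Then $Z\approx Q$ and $U=o(Z)$ as $t\to\infty$, and $Z(s)/Z(t)\to1$ uniformly for $s\in[t,t+1]$.
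\end{lemma}

\begin{proof}
By \eqref{eq:Apsi}, \eqref{eq:Astar}, \eqref{eq:window} and \eqref{eq:EQ} we have
\begin{equation}\label{eq:modes}
[|Z'|]+[|U'-\si U|]=o(Q).
\end{equation}
Fix $\eps=\frac14e^{-\si}$. Then \eqref{eq:ZU}, \eqref{eq:EQ} and \eqref{eq:modes} give $Q(t+1)\leq\eps Q+C_0(|Z|+|U|)$ for large $t$.

Choose $\tau>0$ with $1+2C_0\tau\leq e^{\si/2}$ and set $Y=|Z|+\tau Q$. Then
\[
Y(t+1)\leq(1+C_0\tau)Y+C_0\tau|U| .
\]
Let $\vartheta\in(0,1]$, and suppose that $|U|\geq\vartheta Y$ at a sufficiently large time $t$. Then $|U(t+1)|\geq e^{\si/2}|U|\geq\vartheta Y(t+1)$. By induction $|U|$ is unbounded, which is false. Hence $U=o(|Z|+Q)$, and $Q(t+1)\leq2\eps Q+2C_0|Z|$ for large $t$.

Let $K=2C_0/\eps$. If $Q>K|Z|$ at time $t$ then $Q(t+1)\leq3\eps Q$. By \eqref{eq:min} this cannot happen at all large integer times. If $Q\leq K|Z|$ at a large time $t$, then $Q(t+1)\leq3\eps K|Z|\leq K|Z(t+1)|$ by \eqref{eq:modes}. So $Q\leq K|Z|$ at all large integer times, and $Q\les|Z|$ at all large times by \eqref{eq:window} and \eqref{eq:modes}. The claims now follow from \eqref{eq:modes} and $0<Z-U\les Q$.
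\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lem:limits} it only remains to exclude a limit with $l=0$. In that case $Z\equiv0$ for $p=(1,\dots,1)$, which contradicts Lemma \ref{lem:neutral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We have already described the set of limits and proved (i).

\emph{Step 1: the order of the rate for $k\geq1$.} By \eqref{eq:ATheta} the function $S=\int\Theta u$ satisfies $S'\leq-\frac12q+C(E+\cN)$, and $0\leq S\les q$. Hence $S(t+1)\leq e^{-c}S+CZ/L$. By Lemma \ref{lem:neutral} we have $L=\log\frac1Z+O(1)$, and the ratio of the values of $Z/L$ at $t+1$ and $t$ tends to $1$. Therefore $S\les Z/L$ and $[q]\les Z/L$. Since $q\leq\eps Q+C_\eps S$ for every $\eps>0$, we also have $q=o(Z)$.

Integrating \eqref{eq:Alog} now gives $L[E_i]=8[V_i]+o(Z)$. So \eqref{eq:Apsi} and \eqref{eq:ZU} yield
\begin{equation}\label{eq:Z}
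Z(t+1)-Z=-\frac8L\sum_{i\leq k}\gamma_i[V_i]+o\Big(\frac ZL\Big),\qquad\sum_{i\leq k}p_i[V_i]=\Big(\frac4\si+o(1)\Big)Z.
\end{equation}
Take $p=(1,\dots,1)$. By \eqref{eq:gamma}, the increments of $(\log Z)^2$ over unit intervals eventually lie between two positive constants. This is the first claim of (ii).

\emph{Step 2: convergence.} For every $k$ we now know that $Q\leq e^{-c\sqrt t}$. So $r=a'-\na H(a)$ is integrable, by \eqref{eq:a}, and $\int_t^\infty|r|^2\les e^{-c_1\sqrt t}$ for some $c_1>0$.

If $M=4\pi$ then $a(t)$ is a single point of $\partial\Om$. If $\cC$ were not a point, it would contain an arc on which $\na H=0$. Then $a(t)$ would travel a fixed distance within this arc infinitely often. This is impossible, since $a'=r$ there.

If $\partial\Om$ is analytic we argue as in \cite{HT}. By the gradient inequality of \cite{Loj}, $H$ equals a constant $H_\infty$ on $\cC$, and $|H-H_\infty|\les|\na H|^\gamma$ near $\cC$ for some $\gamma\in(1,2)$. The function
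\[
h(t)=H_\infty-H(a(t))+\frac12\int_t^\infty|r|^2+e^{-c_1\sqrt t}
\]
tends to zero and satisfies $-h'\geq\frac12|\na H|^2+\frac{c_1}{2\sqrt t}e^{-c_1\sqrt t}$. Hence $h>0$ and $h^{2/\gamma}\les-h'$. Thus $|\na H|\les\sqrt{-h'}\les-(h^{1-1/\gamma})'$ is integrable. So $a(t)$ converges, which proves (iii).

\emph{Step 3: the constant.} Let $k\geq1$ and $\cC=\{a\}$. For $p\in\R^k$ let $\psi_p$ and $\gamma_i(p)$ be given by \eqref{eq:psi} at this configuration. Integration by parts gives
\[
\int e^{\Phi_a}\na\psi_p\cdot\na\psi_{p'}=8\pi\sum_{i\leq k}\beta_i\,p_i'\,\gamma_i(p).
\]
It also shows that $\int e^{\Phi_a}|\na\psi_p|^2$ is the infimum of the integral in \eqref{eq:nu} among functions with the values $p_i$; note that the terms of order $|z|^4$ can be cut off at a vanishing cost. So $\nu(a)>0$ is the least eigenvalue of the map $p\mapsto\gamma(p)$. The off-diagonal entries of this map are negative, by the comparison that gave \eqref{eq:gamma}. By the Perron--Frobenius theorem there is thus $p\in(0,\infty)^k$ with $\gamma(p)=\nu(a)p$.

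For this $p$, \eqref{eq:Z} becomes
\[
Z(t+1)-Z=-\Big(\frac{32\nu(a)}\si+o(1)\Big)\frac ZL .
\]
Hence $t^{-1}(\log Z)^2\to64\nu(a)/\si$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:critical}]
The total mass on $\Sigma$ is $8\pi$. So $F$ is bounded below by Lemma \ref{lem:entropy}(a). By \eqref{eq:min} and Lemma \ref{lem:entropy}(b) every solution is global. The alternative then follows from Theorem \ref{thm:convex}.

Let $\cC\subset\partial\Om$ be the set on which $H$ is maximal, and let $x_0\in\cC$. Let $u_0$ be the multiple of $(\rho^2+|x-x_0|^2)^{-2}$ with mass $4\pi$, or any sufficiently close datum of this mass. Then $\int u_0\log u_0\leq8\pi\log\frac1\rho+C$. The bound $G(x,y)\geq-\frac1\pi\log(|x-x_0|+|y-x_0|)-C$ gives $\frac12\int u_0v_0\geq8\pi\log\frac1\rho-C$. Hence $\int_0^\infty D\leq C$ uniformly in $\rho$, while $Q(0)\to0$ and $a(0)\to x_0$ as $\rho\to0$.

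The proof of \eqref{eq:contract} only used a bound on $\int D$ and the smallness of $Q$ and $\na H(a)$. So $Q\les Q(0)e^{-\si t/2}$ as long as $u$ stays in a fixed small neighbourhood of $\{\de_a:a\in\cC\}$. During this time $W_1(u,\de_a)\les\sqrt Q$, as there is only one point. Also, by \eqref{eq:a},
\[
H(a(t))\geq H(a(0))-C\int_0^t\eta^2\geq H(a(0))-CQ(0).
\]
For small $\rho$ the solution therefore never leaves this neighbourhood. So $Q\to0$ and $u$ is unbounded.
\end{proof}

\appendix
\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
By \eqref{eq:barrier}, the function $w=e^{-7\Phi_a/8}\approx d^{7/2}$ satisfies $\partial_nw=0$ and $\cL_aw\leq-cd^{3/2}$. Given $f\in C^0_{3/2}$, we solve the equation on $\{d>\eps\}$ with zero data on $\{d=\eps\}$. The maximum principle gives $|\zeta|\les w$. We apply Schauder estimates on dyadic annuli and let $\eps\to0$. Uniqueness also follows from the maximum principle. Thus $\cL_a-\tau$ is an isomorphism from the functions in $C^2_{7/2}$ with $\partial_n\zeta=0$ onto $C^0_{3/2}$.

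If $f\in C^0_{5/2}$ then $\cL^0\zeta\in C^0_{5/2}$ near $a_i$. The homogeneous solutions of $\cL^0$ have degrees $2\pm\sqrt{4+j^2}$, $j\in\mathbb N_0$. The only one with degree in $[\frac72,\frac{21}5]$ is $|z|^4$. The expansion therefore follows by separation of variables \cite{Kon}, and $c_i$ is a bounded linear functional of $(\zeta,\cL^0\zeta)\in C^2_{7/2}\times C^0_{11/5}$.

For $a$ near a fixed configuration we pull back by diffeomorphisms of $\bar\Om$ which depend smoothly on $a$, preserve the normal direction, and identify the charts near the points $a_i$. The resulting isomorphisms between fixed Banach spaces depend smoothly on $a$. Hence so does the pull-back of $\zeta$ in $C^2_{7/2}$. This gives the continuity of $c_i$, and $|\partial_a\zeta|\les d^{7/2}+|\na\zeta|\les d^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Here $\mu=u\,dx$ on $\Sigma$, and $|x-y|$ is the distance in $\Sigma$. The form of $G$ in our charts gives, for any fixed $\rho_0>0$,
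\[
2F(u)\geq\int_\Sigma u\log u-\frac1{4\pi}\int\!\!\int_0^{\rho_0}\mu(B_s(x))\frac{ds}s\,d\mu(x)-C .
\]
We also use that $\int u\log u\geq\int uf-C$ whenever $\int e^f\leq C$.

For (b), let $I(x)$ be the inner integral and choose $\beta\in(\frac m2,4\pi)$. By Jensen's inequality $\int e^{I/\beta}\leq C$. So $\int I\,d\mu\leq\beta\int_\Sigma u\log u+C$, which gives the claim.

For (a), choose $\rho_0$ so that all balls of radius $10\rho_0$ have mass at most $9\pi$. Let $r(x)$ be the minimum of $\rho_0$ and the least radius for which $\mu(B_r(x))=6\pi$. This function is $1$-Lipschitz. Two balls of mass $6\pi$ inside a ball of radius $10\rho_0$ must meet. So $\{r<\rho_0\}$ consists of a bounded number of clusters, of diameter at most $2\rho_0$ and at least $9\rho_0$ apart. Let $r$ attain its minimum $r_i$ on the $i$th cluster at $x_i$. On this cluster $|x-x_i|\leq2r(x)$.

We split the inner integral at $s=r(x)$. Let $n_i(s)=\min(\mu(B_s(x_i)),8\pi)$. By the hypothesis of (a),
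\[
\int\!\!\int_{r(x)}^{\rho_0}\mu(B_s(x))\frac{ds}s\,d\mu\leq\sum_i\int_{r_i}^{\rho_0}\mu(B_{3s}(x_i))^2\frac{ds}s\leq\sum_i\int_{r_i}^{\rho_0}n_i^2\frac{ds}s+C .
\]
Let $w=1+\sum r_i\max(r_i,|x-x_i|)^{-3}$. We integrate $\log w\geq0$ only over the largest ball around each $x_i$ which has radius at most $\rho_0$ and mass at most $8\pi$. This gives
\[
\int\log w\,d\mu\geq\sum_i\int_{r_i}^{\rho_0}(3n_i-8\pi)\frac{ds}s-C\geq\frac1{4\pi}\sum_i\int_{r_i}^{\rho_0}n_i^2\frac{ds}s-C,
\]
since $(n_i-4\pi)(n_i-8\pi)\leq0$ for $s\geq r_i$.

It thus suffices to show that $\int we^{I/4\pi}\leq C$, where now $I(x)=\int_0^{r(x)}\mu(B_s(x))\frac{ds}s$. As $\mu(B_{r(x)}(x))\leq6\pi$, Jensen's inequality gives
\[
e^{I(x)/4\pi}\les1+\int_{|x-y|<r(x)/2}\Big(\frac{r(x)}{|x-y|}\Big)^{3/2}d\mu(y).
\]
We have $\int w\les1$ and $w\les r^{-2}$, and $r(x)\approx r(y)$ on the domain of integration. The bound follows by integrating first in $x$.
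\end{proof}

\end{document}
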